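\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{result}{Main Result}
\newtheorem*{corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Perf}{Perf}
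\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\id}{id}

\title[Homological mirror symmetry with nonabelian groups]{Homological mirror symmetry for Landau--Ginzburg models with nonabelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Berglund--H\"ubsch--Krawitz duality has a conjectural extension to groups $G=S\ltimes H$, where $H$ is diagonal and $S$ permutes the variables. We prove homological mirror symmetry for this extension, for every invertible polynomial $W$ and every such group. The orbifold Fukaya--Seidel category of $(W,G)$ is equivalent to the category of matrix factorizations of the dual pair, twisted by the class in $H^2(S,\CC^*)$ of the Pin cover of $S$. The twist cannot be omitted in general. We prove that it vanishes when $S$ satisfies the Parity Condition of Ebeling and Gusein-Zade.
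\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the symplectic geometry of one space (the A-model) is equivalent to the complex geometry of another (the B-model). The first test of a proposed mirror pair is a comparison of state spaces. Kontsevich's homological mirror symmetry asks for an equivalence of the categories of branes. For a Landau--Ginzburg (LG) model $(W,G)$, these are the orbifold Fukaya--Seidel category $\cF(W,G)$ on the A side and the category $\MF(W,G)$ of equivariant matrix factorizations on the B side.

If $W$ is an invertible polynomial and $H$ is a group of diagonal symmetries, the mirror of $(W,H)$ is the pair $(W^T,H^T)$ of Berglund, H\"ubsch, Henningson and Krawitz \cite{BH,BHe,Kr}. Now let $S$ be a group of permutations of the variables that preserves $W$ and $H$, and put $G=S\ltimes H$. Takahashi (see \cite{EG1}), and independently Priddis, Ward and Williams \cite{PWW}, proposed that the mirror of $(W,G)$ is $(W^T,G^\vee)$, where
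\[
G^\vee=S\ltimes H^T .
\]
This rule fails for some groups. Ebeling and Gusein-Zade \cite{EG1,EG2} conjectured that it produces mirror pairs when $S$ satisfies their \emph{Parity Condition} (PC):
\[
\dim(\CC^N)^{S'}\equiv N\pmod 2\quad\text{for every subgroup }S'\le S .
\]
The rule has been tested on Euler characteristics, zeta functions and state spaces \cite{BI,EG1,EG2,PWW}. In particular, Clawson, Johnson, Morais, Priddis and White \cite{CJMPW} construct an isomorphism of state spaces under two technical conditions, which hold when $S$ has odd prime order. They also give groups for which these conditions fail.

In this article we prove the homological form of the conjecture, and we find the correction that makes it true for all $S$. Let $\tilde S\subset\Pin_N$ be the preimage of $S\subset O_N$, and let $\alpha\in H^2(S,\CC^*)$ be the class of this double cover. We write $\MF^\alpha$ for matrix factorizations on which the group acts projectively with multiplier $\alpha$.

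\begin{result}
Let $W$ be an invertible polynomial and let $G=S\ltimes H$ be as above, with no condition on $S$ or $H$. There is an equivalence of $\ZZ/2$-graded $A_\infty$-categories
\[
\cF(W,G)\simeq\MF^\alpha(W^T,G^\vee).
\]
\end{result}

This is a special case of Theorem~\ref{thm:main}, which also gives the $\ZZ$-graded versions. In Section~\ref{sec:PC} we show that PC forces $\alpha$ to vanish.

\begin{corollary*}
If $S$ satisfies the Parity Condition, then $\cF(W,G)\simeq\MF(W^T,G^\vee)$.
\end{corollary*}

The earlier categorical results that we know of concern diagonal groups. For $G$ trivial, the graded statement is the homological Berglund--H\"ubsch conjecture. It was proved by Futaki and Ueda for Brieskorn--Pham polynomials and for sums of polynomials of types A and D \cite{FU1,FU2}, and by Habermann and Smith in two variables \cite{HS}. Polishchuk and Varolgunes \cite{PVar} treat chain polynomials, up to some foundational points. Habermann \cite{Ha} treats diagonal groups in two variables. Our proof does not assume the diagonal case.

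The plan of the proof comes from work of Seidel, Efimov and Sheridan \cite{Se2,Ef,Sh}. One finds a Lagrangian whose Floer algebra in the complement of a divisor is an exterior algebra, and then identifies the deformation caused by discs that cross the divisor. For invertible polynomials, deforming from $(\CC^*)^N$ to $\CC^N$ is proposed in the introduction of \cite{Ga}, where it is attributed to work of Gammage and Smith. It is also observed there that gradings allow only the monomials of $W^T$ to appear.

To carry out this plan with permutations, we write down an explicit $S$-invariant Lagrangian $K\cong\RR^N$, modelled on a filling of Sheridan's sphere \cite{Sh}. We show that every monomial of $W^T$ does appear, by a count modulo $2$ against a product torus. Serre duality and the connectedness of the Dynkin diagram of $W$ then show that the translates of $K$ generate. The class $\alpha$ arises because $S$ acts on $K$, while only $\tilde S$ acts on its Pin structure. This is the type of obstruction that Cho and Hong \cite{CH} call a spin profile.

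The paper is organized as follows. Section~\ref{sec:poly} fixes the groups and gradings, and Section~\ref{sec:cats} defines the two categories. Section~\ref{sec:def} contains the deformation theory and Section~\ref{sec:K} the Floer theory. The mirror theorem is proved in Section~\ref{sec:main}. Section~\ref{sec:PC} treats the Parity Condition, and Section~\ref{sec:examples} gives examples.

\section{Invertible Polynomials and their Graded Symmetries}\label{sec:poly}

\subsection{The polynomial $W$}
As in \cite{CJMPW}, an invertible polynomial is a disjoint sum of polynomials
\[
x^{a},\qquad x_1^{a_1}x_2+\dots+x_{m-1}^{a_{m-1}}x_m+x_m^{a_m},\qquad x_1^{a_1}x_2+\dots+x_m^{a_m}x_1,
\]
with $a\ge 2$ and all $a_i\ge2$. We write $W=\sum_{i=1}^NM_i$ with $M_i=\prod_jx_j^{A_{ij}}$, ordered so that $A_{ii}\ge2$. If $v_j$ is the $j$-th column of $A$, then $W^T=\sum_jy^{v_j}$. Both polynomials have an isolated critical point. Their weights $q=A^{-1}\one$ and $\bar q=(A^T)^{-1}\one$ are positive, where $\one=(1,\dots,1)$.

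For $m\in\ZZ^N$ we put $|m|=\sum m_i$. For $I\subseteq\{1,\dots,N\}$ we put $e_I=\sum_{i\in I}e_i$.

\begin{lemma}\label{lem:arith}
Let $n\in\ZZ^N$.
\begin{enumerate}
\item If $n\ge0$ and $An=e_I-e_{I'}$, then $n=0$ and $I=I'$.
\item If $An=e_I$ and $2|n|=|I|$, then $I=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we have $1\ge(An)_j\ge2n_j$. For (2), the equation $\langle\bar q,v_j\rangle=1$ gives $\bar q_j\le\frac12$, with equality only if $v_j=2e_j$. Since $\langle\bar q,e_I\rangle=|n|=|I|/2$, equality holds for all $j\in I$. Hence $n=e_I/2$, which is integral only if $I=\emptyset$.
\end{proof}

\subsection{The groups}
The \emph{maximal grading group} of $W^T$ is
\[
L=\ZZ^N/\langle v_j-v_l\rangle_{j,l},
\]
and $c\in L$ denotes the common class of the $v_j$. The group $\Gamma=\Hom(L,\CC^*)$ acts diagonally on the variables $y_i$, and it multiplies $W^T$ by the character $c$. On the other side, $m\mapsto\exp(2\pi\ii A^{-1}m)$ identifies $L/\ZZ c$ with the group $G_W^{diag}$ of diagonal symmetries of $W$.

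For a subgroup $P\le L$, let $P^\perp\le\Gamma$ be its annihilator. If $P$ is the preimage of $H\le G^{diag}_W$, then $P^\perp$ is the dual group $H^T$.

Let $\Sigma$ be the group of permutations that preserve $W$. These are the permutation matrices that commute with $A$, so $\Sigma$ acts on $L$ and $\Gamma$ and preserves $W^T$. We fix a subgroup $S\le\Sigma$.

\begin{definition}
Let $\cU$ be the linear category whose objects are the elements of $S$, and in which $\cU(\sigma,\sigma')$ is the line spanned by the two lifts of $\sigma'^{-1}\sigma$ to $\tilde S$, one being the negative of the other. Composition is multiplication in $\tilde S$. The group $S$ acts on $\cU$ by left multiplication on objects and by the identity on these lines.
\end{definition}

All objects of $\cU$ are isomorphic. So tensoring with $\cU$ does not change a category up to equivalence, but it twists an action of $S$ by $\alpha$.

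\section{The Two Categories}\label{sec:cats}

\subsection{Conventions}
Categories are $A_\infty$-categories over $\CC$, graded by a cohomological \emph{degree} in $\ZZ$. They may carry a second grading, the \emph{weight}, which all operations preserve and which produces no signs. Group actions are strict. We write $\Perf$ for the split-closed triangulated envelope. A \emph{Morita equivalence} is a cohomologically fully faithful functor whose image split-generates.

We use two coefficient rings,
\[
R=\CC[r_1,\dots,r_N]\longrightarrow\KK=\CC[r^{\pm1}],\qquad r_j\mapsto r .
\]
Here $r_j$ has degree $2$ and weight $v_j\in\ZZ^N$, and $r$ has degree $2$ and weight $c\in L$. The group $S$ permutes the $r_j$. We put $\mathfrak m=(r_1,\dots,r_N)$. If weights are forgotten, a $\KK$-linear category is the same as a $\ZZ/2$-graded one.

If a group $\Pi$ acts on $\cC$, the \emph{crossed product} $\cC\rtimes\Pi$ has the same objects and has morphisms $\bigoplus_{\pi\in\Pi}\cC(Z,\pi Z')$. For finite $\Pi$, the category $\Perf(\cC\rtimes\Pi)$ is the category of equivariant objects of $\Perf\cC$.

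If $\cC$ has weights in $L$ and $P\le L$, let $\cC_P$ have objects $\ell Z$, for $\ell\in L$ and $Z\in\cC$, and morphisms
\[
\cC_P(\ell Z,\ell'Z')=\bigoplus_{p\in P}\cC(Z,Z')_{\ell'-\ell+p}.
\]
Then $L$ acts on $\cC_0$, and $\cC_P=\cC_0\rtimes P$. We call a weight-preserving functor $\cC\to\cC'$ a Morita equivalence if $\cC_0\to\cC'_0$ is one. Equivariant Morita equivalences induce Morita equivalences of crossed products.

\subsection{The B-model}
For a closed subgroup $\Gamma'\le S\ltimes\Gamma$, let $\MF(W^T,\Gamma')$ be the split-closed dg category of $\Gamma'$-equivariant matrix factorizations of finite rank. In it, $[2]$ is the twist by $c$. For $S$-invariant $P$, let $\MF^\alpha(W^T,S\ltimes P^\perp)$ be the analogous category of $\tilde S\ltimes P^\perp$-equivariant factorizations on which $-1\in\tilde S$ acts by $-1$. If $\alpha=0$, then $\tilde S$ has a character sending $-1$ to $-1$, and tensoring with it identifies $\MF^\alpha$ with $\MF$.

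Give $y_i$ degree $0$ and weight $-e_i$. Let $\zeta_i$ be odd variables of degree $-1$ and weight $-e_i$. Put
\[
w=\sum_jr_jy^{v_j},\qquad w_i=\int_0^1(\partial_iw)(sy)\,ds,\qquad \delta=\sum_i\bigl(y_i\partial_{\zeta_i}+w_i\zeta_i\bigr).
\]
The operator $\delta$ is $S$-invariant, has degree $1$ and weight $0$, and satisfies $\delta^2=w$. Let
\[
\cB=\End_{R[y]}\bigl(R[y]\otimes\Lambda(\zeta_1,\dots,\zeta_N)\bigr),\qquad\text{with differential }[\delta,-].
\]
Setting $r_j=1$ in $\delta$ gives the Koszul factorization $E\in\MF(W^T,\Gamma)$ of the residue field at the origin, and
\[
\cB_\KK:=\cB\otimes_R\KK=\bigoplus_{\ell\in L}\hom(E,E(-\ell)).
\]
We use two known results.
\begin{itemize}
\item[(B1)] For every $P\le L$, the twists $E(\ell)$ split-generate $\MF(W^T,P^\perp)$. See \cite{Dy} and, for the equivariant versions, \cite[\S2]{PV1} and \cite[\S2]{PV2}.
\item[(B2)] $\MF(W^T,\Gamma)$ has a full exceptional collection \cite[Theorem 1.1]{FKK}.
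\end{itemize}

\begin{lemma}\label{lem:Bcross}
For $S$-invariant $P\le L$, we have $\Perf\bigl((\cB_\KK\otimes\cU)_P\rtimes S\bigr)\simeq\MF^\alpha(W^T,S\ltimes P^\perp)$.
\end{lemma}
\begin{proof}
The character group of $\Gamma/P^\perp$ is $P$. So $(\cB_\KK)_P$ is the full subcategory of $\MF(W^T,P^\perp)$ on the objects $E(-\ell)$. The forgetful functor from $\MF^\alpha(W^T,S\ltimes P^\perp)$ has the two-sided adjoint $E'\mapsto\bigoplus_\sigma\sigma E'\otimes\cU(1,\sigma)$. By adjunction, the crossed product is equivalent to the full subcategory on the objects induced from the $E(-\ell)$. Since $|S|$ is invertible, every object is a summand of the induction of its restriction. Now apply (B1).
\end{proof}

\subsection{The symplectic manifold and the stop}
We call a smooth function $\Psi:\CC^N\setminus0\to\RR_{>0}$ an \emph{admissible potential} if it is strictly plurisubharmonic, is invariant under $\Sigma\ltimes U(1)^N$, and satisfies
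\[
\Psi(e^{sq_1}x_1,\dots,e^{sq_N}x_N)=e^s\Psi(x)\qquad(s\in\RR).
\]
For any invariant homogeneous $\Psi$, the Levi form of $\log\Psi$ annihilates the Euler vector field. So $\Psi$ is admissible exactly when its level sets are strictly pseudoconvex. In that case $\log\Psi$ is plurisubharmonic, and its Levi form has only the Euler line as kernel. An example is the function $h$ whose level set $h=1$ is the unit sphere.

Smooth $\Psi$ invariantly inside $\{\Psi<1/8\}$, and let $X$ be $\CC^N$ with the Liouville form $\lambda=\frac1{2\pi}d^c\Psi$. At infinity the Liouville field is the Euler field, so the standard complex structure is cylindrical. The Reeb flow on $\partial_\infty X=\{\Psi=1\}$ is
\[
\Theta_s(x)=(e^{2\pi\ii sq_1}x_1,\dots,e^{2\pi\ii sq_N}x_N).
\]
The page $F=\{W>0\}\cap\partial_\infty X$ is the Milnor fibre $W^{-1}(1)$, with the Liouville form given by the exhausting potential $\log\Psi$. This potential has compact critical set, because $W$ has an isolated singularity. Let $F_0\subset F$ be a sublevel set containing the critical set. The \emph{stop} is $\mathfrak f=\Theta_{1/2}F_0$, the fibre of $W$ over $-\infty$. The map $(\tau,p)\mapsto\Theta_\tau p$ gives coordinates $(-\frac12,\frac12)\times F$ on the locus $W\notin\RR_{\le0}$, in which the contact form is $d\tau+\lambda|_F$.

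Admissible potentials form a convex set, so all choices give equivariantly deformation equivalent pairs $(X,\mathfrak f)$. We use the following choice. Put $Y=(\CC^*)^N$ and $D=X\setminus Y=\bigcup_jD_j$, where $D_j=\{x_j=0\}$. Also put
\[
\Psi_0=\sum_i|M_i|,\qquad\Omega_\eta=\{x\in Y:|M_i|\ge\eta\Psi_0\text{ for all }i\}.
\]

\begin{lemma}\label{lem:potential}
For $0<\eta<1/N$ there is an admissible potential $\Psi\ge\Psi_0$ that equals $\Psi_0$ near $\Omega_\eta$.
\end{lemma}
\begin{proof}
For small $\varepsilon>0$, the function $\Psi_1=(1-\varepsilon^{3/2})\sum_i(|M_i|^2+\varepsilon^2h^2)^{1/2}$ is admissible. On $D\setminus0$ some $M_i$ vanishes, so $\Psi_1\ge(1-\varepsilon^{3/2})(\Psi_0+\varepsilon h)>\Psi_0$ there. The set $\Omega_\eta$ is compact modulo scaling, so on it $\Psi_1\le(1-\varepsilon^{3/2})(1+O(\varepsilon^2))\Psi_0<\Psi_0$. The function $\Psi_0$ is smooth and strictly plurisubharmonic on $Y$. Take the regularized maximum $\Psi=\int\max(s\Psi_0,\Psi_1)g(s)\,ds$, where $g$ is a smooth probability density of mean $1$ supported close to $1$.
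\end{proof}

\subsection{The A-model}\label{sec:Amodel}
We use the partially wrapped Fukaya category of Ganatra, Pardon and Shende \cite{GPS1,GPS2}. A \emph{brane} is an exact Lagrangian that is cylindrical at infinity and disjoint from $\mathfrak f$, with a Pin structure and a grading relative to $(dx_1\wedge\dots\wedge dx_N)^{\otimes2}$. Degrees and signs are those of \cite[\S\S11--12]{Se1}.

The group $S$ preserves this quadratic form, so it acts on branes. An element $m\in\ZZ^N$ acts by transport along the path $\exp(2\pi\ii sA^{-1}m)$, $0\le s\le1$. Each $v_j$ acts as the shift $[-2]$, so we obtain an action of $S\ltimes L$. Orientation lines depend on gradings only modulo $2$, naturally and compatibly with gluing (compare \cite[(11k)]{Se1}). Hence $\bigoplus_{\ell\in L}CF(Z,\ell Z')$ is a free $\KK$-module with weights in $L$.

We apply the construction of \cite[\S3]{GPS1} to these modules. Choose countably many branes $Z$, representing all isotopy classes, and for each a generic cofinal sequence $Z^{(0)},Z^{(1)},\dots$ of positive wrappings in the complement of $\mathfrak f$. The directed category $\cO$ has objects $(\sigma,Z,a)$ with $\sigma\in S$. Such an object stands for the brane $\sigma Z^{(a)}$, and we call $a$ its \emph{level}. Morphisms to a lower level are the modules above. The only other morphisms are multiples of identities. The finite group $S\ltimes G_W^{diag}$ acts freely on the formal translates of the $Z^{(a)}$, so regular almost complex structures can be chosen equivariantly, one orbit of tuples at a time.

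Let $\cW$ be the localization of $\cO$ at the continuation elements. It is $\KK$-linear, has weights in $L$, and carries an action of $S$. The category $\cW_0$ is the partially wrapped Fukaya category of $(X,\mathfrak f)$, with its action of $S\ltimes L$. (Localizing over $\CC$ instead of $\KK$ gives a quasi-equivalent category, by (A1) below.)

\begin{definition}
For $S$-invariant $P\le L$, the \emph{orbifold Fukaya--Seidel category} is
\[
\cF(W,S\ltimes P)=\Perf\bigl(\cW_0\rtimes(S\ltimes P)\bigr)=\Perf(\cW_P\rtimes S).
\]
We write $\cF(W)=\Perf\cW_0$. If $P$ is the preimage of $H\le G_W^{diag}$, we obtain the $G$-equivariant $\ZZ/2$-graded Fukaya--Seidel category for $G=S\ltimes H$, and we denote it by $\cF(W,G)$.
\end{definition}

We use the following standard facts.
\begin{itemize}
\item[(A1)] \cite[\S3]{GPS1} Consider a directed category $\cO$ with cofibrant morphism complexes. Suppose its objects form sequences $Z^{(0)}\leftarrow Z^{(1)}\leftarrow\cdots$ joined by elements of a set $C$ of cocycles. If each functor $\varinjlim_aH\cO(Z^{(a)},-)$ inverts $C$, then it equals $H\cO[C^{-1}](Z^{(0)},-)$. In particular, the cohomology of $\cW_0$ is wrapped Floer cohomology $HW$.
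\item[(A2)] \cite[\S3]{GPS1}, \cite[\S2]{GPS2} A positive isotopy whose boundary eventually leaves every compact subset of $\partial_\infty X\setminus\mathfrak f$ is cofinal. If a positive isotopy stays disjoint from $Z'$ at infinity, its continuation element induces an isomorphism on $HF(-,Z')$.
\item[(A3)] Up to deformation, $(X,\mathfrak f)$ is the pair attached to the Lefschetz fibration of a Morsification of $W$; see \cite[\S6]{GP} for the passage from Stein to Weinstein fibrations. So $\cF(W)$ is generated by an exceptional collection of Lefschetz thimbles \cite{GPS2}. The Euler form on pairs of thimbles, taken in order, is the intersection form of the vanishing cycles up to sign. The intersection graph of the vanishing cycles is connected \cite[Chapter 3]{AGV}.
\end{itemize}
The boundaries of the thimbles lie near a page parallel to the stop. We place them in $\{|\tau|<1/8\}$.

\begin{lemma}\label{lem:wrap}
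Suppose $\partial Z$ and $\partial Z'$ lie in $(-\frac12,\frac12)\times F$ and $\min_{\partial Z}\tau>\max_{\partial Z'}\tau$. Then $HF(Z,Z')\to HW(Z,Z')$ is an isomorphism.
\end{lemma}
\begin{proof}
Let $l_s$ be the Liouville flow of $F$. The contact flow $(\tau,p)\mapsto(\frac12-e^{-s}(\frac12-\tau),\,l_{-s}p)$ has Hamiltonian $\frac12-\tau>0$. As $s\to\infty$ it takes $\partial Z$ into every neighbourhood of $\mathfrak f$, without meeting $\partial Z'$. Apply (A2).
\end{proof}

The next lemma is the familiar relation between the Serre functor and the monodromy. Let $\mathbf j\in L$ be the class of $\one$. It acts as $\Theta_1$.

\begin{lemma}\label{lem:serre}
Let $Z_0$ be a brane with boundary in $\{|\tau|<1/8\}$. For every object $Z$ of $\cF(W)$, the space $HW^*(Z_0,Z)$ is dual to $HW^{N-*}(Z,\mathbf jZ_0)$.
\end{lemma}
\begin{proof}
Put $Z_1=\Theta_{1/4}Z_0\cong Z_0$ and $Z_2=\Theta_{3/4}Z_0=\Theta_{-1/4}\mathbf jZ_0\cong\mathbf jZ_0$, perturbed on a compact set for transversality. Ordinary Floer cohomology does not involve the stop, so the positive rotation from $Z_1$ to $Z_2$ has a continuation element $e\in HF^0(Z_2,Z_1)$. By Poincar\'e duality and Lemma~\ref{lem:wrap}, $e$ is a functional on $HF^N(Z_1,Z_2)=HW^N(Z_1,Z_2)$. It gives a pairing
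\[
HW^{N-*}(Z,Z_2)\otimes HW^*(Z_1,Z)\longrightarrow HW^N(Z_1,Z_2)\longrightarrow\CC
\]
that is natural in $Z$. By (A3), it is enough to show that the pairing is perfect when $Z$ is a thimble.

In that case all three groups are ordinary Floer groups, by Lemma~\ref{lem:wrap}. By the cyclic symmetry of triangles \cite[(12e)]{Se1}, the induced map $HF(Z_1,Z)\to HF(Z,Z_2)^\vee=HF(Z_2,Z)$ is multiplication by $e$, up to sign. The rotation from $Z_1$ to $Z_2$ avoids $\{|\tau|<1/8\}$ at infinity, so this map is an isomorphism by (A2).
\end{proof}

\section{Deformations of the Exterior Algebra}\label{sec:def}

Let $\Lambda$ be the exterior algebra on generators $\theta_i$ of degree $1$ and weight $e_i$, permuted by $S$. It has a basis of monomials $\theta_I$, and $\theta_\emptyset=1$.

\begin{definition}
A \emph{deformation} is an $R$-linear, weight-preserving, $S$-equivariant $A_\infty$-structure on $R\otimes\Lambda\otimes\cU$ such that $\mu^1=0$ and the composition is the standard one modulo $\mathfrak m$.
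\end{definition}

By Lemma~\ref{lem:arith}(1), an $R$-linear weight-preserving endomorphism of $R\otimes\Lambda$ is diagonal in the basis $\theta_I$, with constant entries. In particular, the condition $\mu^1=0$ is automatic.

Let $u_i$ be variables of degree $0$ and weight $-e_i$. The weight zero part of $R[[u]]\otimes\Lambda$ has the following bases in low degrees:
\begin{equation}\label{eq:low}
\text{degree }0:\ 1;\qquad\text{degree }1:\ u_i\theta_i;\qquad\text{degree }2:\ r_ju^{v_j}\ \text{ and }\ u_iu_l\theta_i\theta_l\ \ (i<l).
\end{equation}
Regard $\beta=\sum u_i\theta_i$ as an endomorphism of the object $1\in S$. Since $\mu^2(\beta,\beta)\equiv0$ modulo $\mathfrak m$, we get
\begin{equation}\label{eq:kappa}
\sum_d\mu^d(\beta,\dots,\beta)=\sum_j\kappa_jr_ju^{v_j}
\end{equation}
for some $\kappa_j\in\CC$. We call these numbers the \emph{coefficients} of the deformation.

\begin{lemma}\label{lem:functor}
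Let $\Phi$ be an $R$-linear weight-preserving $A_\infty$-functor from a category with $\mu^1=0$ to a deformation. Let $Z_0,\dots,Z_d$ be objects with $\hom(Z_a,Z_b)=R\otimes\Lambda$ for $a<b$. Let $\beta_a=\sum u_i\theta_i\in\hom(Z_{a-1},Z_a)$, and suppose that $\mu^2(\beta_{a+1},\beta_a)\equiv0$ modulo $\mathfrak m$ for all $a$. Then
\[
\Phi^1\mu^d(\beta_d,\dots,\beta_1)=\mu^d(\Phi^1\beta_d,\dots,\Phi^1\beta_1).
\]
Moreover, the coefficients of any deformation satisfy $\kappa_{\sigma(j)}=\kappa_j$ for $\sigma\in S$.
\end{lemma}
\begin{proof}
By \eqref{eq:low}, each $\mu^l$ applied to consecutive $\beta_a$ is a scalar multiple of $1$. The element $\Phi^l(\beta,\dots,\beta)$ has degree $1$ and order $l$ in $u$. The element $\Phi^l(\beta,\dots,1,\dots,\beta)$ has degree $0$ and order $l-1$ in $u$. By \eqref{eq:low}, both vanish for $l\ge2$. What remains of the functor equation is the stated identity.

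All objects of a deformation are isomorphic, and the morphism modules are free. So the inclusion of the object $1$ has an $R$-linear weight-preserving quasi-inverse \cite[Theorem 2.9]{Se1}. Applying the identity to it shows that \eqref{eq:kappa} holds at every object with the same $\kappa_j$. Equivariance then gives the last claim.
\end{proof}

The following is an equivariant form of the finite determinacy arguments of \cite{Se2,Ef}.

\begin{proposition}\label{prop:rigid}
Any two deformations all of whose coefficients are nonzero are isomorphic, by an $R$-linear, weight-preserving, $S$-equivariant $A_\infty$-functor.
\end{proposition}
\begin{proof}
Call the structures $\mu,\mu'$ and their coefficients $\kappa,\kappa'$. Rescaling $\theta_i$ by $e^{s_i}$ multiplies $\kappa_j$ by $e^{\langle s,v_j\rangle}$. Choose logarithms of the $\kappa'_j/\kappa_j$ that are constant on $S$-orbits. The solution of $A^Ts=\log(\kappa'/\kappa)$ is then $S$-invariant. So we may assume $\kappa=\kappa'$.

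Say that a Hochschild cochain has \emph{order} $d-1+2p$ if it has $d$ inputs and is homogeneous of polynomial degree $p$ in the $r_j$. The Gerstenhaber bracket adds orders. The order $1$ part of both structures is the standard composition. Suppose that $\mu$ and $\mu'$ agree in orders less than $o$, where $o\ge2$. The $A_\infty$-equations in order $o+1$ say that the order $o$ part $\gamma$ of $\mu-\mu'$ is a cocycle in $R\otimes CC^*(\Lambda\otimes\cU)$.

Restriction to one object induces an isomorphism on Hochschild cohomology. So does the Hochschild--Kostant--Rosenberg map
\[
CC^*(\Lambda)\to\CC[[u]]\otimes\Lambda,\qquad\gamma\mapsto\sum_d\gamma^d(\beta,\dots,\beta),
\]
whose target has zero differential (see \cite{Se2}). Our $\gamma$ maps to zero because $\kappa=\kappa'$. Hence $\gamma$ is the coboundary of a weight zero cochain $\gamma'$ of order $o-1$, all of whose components have at least one input. Averaging over $S$ makes $\gamma'$ invariant.

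The formal diffeomorphism $\id\pm\gamma'$ makes the structures agree in order $o$, and by Lemma~\ref{lem:functor} it does not change the coefficients. For a fixed number of inputs, degrees bound $p$. So the infinite composition of these diffeomorphisms stabilizes in each arity.
\end{proof}

\begin{proposition}\label{prop:B}
The category $\cB\otimes\cU$ is $S$-equivariantly homotopy equivalent over $R$ to a deformation with all $\kappa_j=\pm1$.
\end{proposition}
\begin{proof}
This is a form of the computations in \cite{Dy,Ef}. The cohomology of $\cB/\mathfrak m$ is $\Lambda$, with $\theta_i=\partial_{\zeta_i}$. Choose a homogeneous $S$-equivariant contraction onto it, and apply homological perturbation over $R$. The series in the $r_j$ terminate, because the degrees in $\cB/\mathfrak m$ are bounded. We obtain an $A_\infty$-structure on $R\otimes\Lambda$ and a homotopy equivalence $\Phi$ from $\cB$ to it. Tensoring with $\cU$ gives a deformation.

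To find its coefficients, put
\[
\delta_u=\sum_i(y_i+u_i)\partial_{\zeta_i}+\sum_i\Bigl(\int_0^1(\partial_iw)(sy-(1-s)u)\,ds\Bigr)\zeta_i .
\]
Then $\delta_u^2=w(y)-w(-u)$, so $\gamma=\delta_u-\delta$ satisfies $[\delta,\gamma]+\gamma^2=-w(-u)$. By \eqref{eq:low} we have $\sum_d\Phi^d(\gamma,\dots,\gamma)=\beta$, and $\Phi^d(\gamma,\dots,1,\dots,\gamma)=0$ for $d\ge2$. The functor equation gives $\sum_d\mu^d(\beta,\dots,\beta)=\pm w(-u)$.
\end{proof}

\section{The Lagrangian Mirror to the Origin}\label{sec:K}

We now construct a deformation inside $\cW$. Put $k_0=\max_j|v_j|\ge2$ and
\[
s_\infty=\frac1{10N},\qquad s_a=(1-2^{-a})s_\infty\quad(a=0,1,2,\dots).
\]
Three more constants are chosen, in this order: a large $\rho$, a small $\epsilon_0$, and a small $\eta$. The last one determines $\Psi$ through Lemma~\ref{lem:potential}.

\subsection{Coordinates}
On the universal cover of $Y$ put
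\[
\phi_i=\frac{\arg M_i}{2\pi},\qquad t_i=\frac{\partial\Psi}{\partial\log|M_i|},\qquad\text{so that}\quad\lambda=\sum_it_i\,d\phi_i .
\]
These are action-angle coordinates. The moment map of $U(1)^N$ is $A^Tt$, and it identifies $Y/U(1)^N$ with $\RR_{>0}^N$. Since $A$ has nonnegative entries, the range of $t$ contains $\RR^N_{>0}$. Where $\sum t_i>1/8$ we are outside the smoothing region, and $\sum t_i=\Psi$. The part of this region where $t_i\ge\eta\sum_lt_l$ for all $i$ lies in $\Omega_\eta$, and there $t_i=|M_i|$.

An element $m\in\ZZ^N$ acts by $\phi\mapsto\phi+m$, the deck group is $A\ZZ^N$, and $\Theta_s$ acts by $\phi\mapsto\phi+s\one$. Where all $t_i>0$ we put
\[
z_i=\sqrt{t_i}\,e^{\pi\ii\phi_i}.
\]
Then $\lambda=\frac1\pi\sum\operatorname{Im}(\bar z_i\,dz_i)$ is the radial Liouville form. On $\Omega_\eta$ the $z_i=M_i^{1/2}$ are holomorphic.

\begin{lemma}\label{lem:Wz}
If all $t_i>0$ and $\Psi\ge1$, then $|W-\sum z_i^2|\le2\Psi\sqrt{-\log(1-N\eta)}$.
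\end{lemma}
\begin{proof}
By homogeneity assume $\Psi=\sum t_i=1$, and put $p_i=|M_i|$. Then $\sum p_i\le1$. A point with $|M_i|=t_i':=(1-N\eta)t_i+\eta$ lies in $\Omega_\eta$ and also has $\Psi=1$. As a function of the $\log|M_i|$, the unsmoothed $\log\Psi$ is convex, with gradient $t$ at our point. Hence $\sum t_i\log(t'_i/p_i)\le0$. Using $\log s\ge2(1-s^{-1/2})$, we get
\[
-\log(1-N\eta)\ge\sum t_i\log(t_i/p_i)\ge2-2\sum\sqrt{t_ip_i}\ge\sum(\sqrt{t_i}-\sqrt{p_i})^2 .
\]
Since $|M_i-z_i^2|=|p_i-t_i|$, the Cauchy--Schwarz inequality gives the claim.
\end{proof}

\subsection{The Lagrangians $K_a$}
Fix a smooth convex function $\chi$ on $[0,\infty)$ with $\chi=1$ on $[0,1]$ and $\chi(s)=s/2$ for $s\ge3$. For $\xi\in\RR^N$ and $\epsilon>0$ put
\[
\nu_i=\Bigl(\xi_i^2+\frac{\|\xi\|^2}{2N}\Bigr)^{1/2},\qquad f_\epsilon(\xi)=\sum_i\xi_i\,\chi(\epsilon\nu_i).
\]
The function $f_\epsilon$ is symmetric in the $\xi_i$. It equals $\sum\xi_i$ for $\|\xi\|\le1/(2\epsilon)$, and it is homogeneous of degree $2$ for large $\xi$. Its Hessian is $O(\epsilon)$, because $f_\epsilon(\xi)=\epsilon^{-1}f_1(\epsilon\xi)$. From $0\le\chi'\le\frac12$ and $\chi(s)\ge\max(1,s/2)$ we get
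\begin{equation}\label{eq:positive}
\partial_if_\epsilon=\chi(\epsilon\nu_i)+\epsilon\chi'(\epsilon\nu_i)\frac{\xi_i^2}{\nu_i}+\frac{\epsilon\xi_i}{2N}\sum_l\chi'(\epsilon\nu_l)\frac{\xi_l}{\nu_l}
\ \ge\ \chi(\epsilon\nu_i)-\frac{\epsilon|\xi_i|}4\ \ge\ \frac12\chi(\epsilon\nu_i).
\end{equation}
For $0\le s<s_\infty$ put $\epsilon(s)=\epsilon_0(1-s/s_\infty)$, and define
\[
\tilde K(s)=\bigl\{z=e^{\pi\ii s}\bigl(\xi+\ii\nabla f_{\epsilon(s)}(\xi)\bigr):\xi\in\RR^N\bigr\},\qquad\phi\in(s,s+1)^N .
\]
By \eqref{eq:positive} this is a Lagrangian in the universal cover of $Y$, lying over an open unit cube and in $\{\sum t_i\ge N/4\}$. So it projects to an embedded Lagrangian $K(s)\cong\RR^N$ in $X$. This Lagrangian is cylindrical at infinity and $S$-invariant, and it avoids a conical neighbourhood of $D$.

At infinity we have $\sum z_i^2=e^{2\pi\ii s}(1+O(\epsilon_0))\Psi$ and $\lambda(\partial_sz)=(1+O(\epsilon_0))\Psi$. So $K(s)$ is a positive isotopy, and by Lemma~\ref{lem:Wz} its boundary stays in $\{|\tau|<1/8\}$. Give $K(s)$ a grading that is continuous in $s$, and the Pin structure defined by the frame $\partial/\partial\xi_i$.

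Put $K_a=K(s_a)$ and $K=K_0$. We arrange that $K_a$ is the level $a$ term of one of the sequences used in Section~\ref{sec:Amodel}. The \emph{flat part} of $\tilde K_a$ is the region $\|\xi\|\le2^{a-1}/\epsilon_0$. There it is the product of $N$ copies of the line
\[
U_{s_a},\qquad\text{where }U_s=e^{\pi\ii s}(\RR+\ii),\quad\phi\in(s,s+1).
\]
These lines are tangent to the unit circle.

We will also use the product torus $T=\{t_i=\rho^2\text{ for all }i\}$. We take $\rho$ larger than the modulus of every intersection point of the lines $\pm U_{s_a}$ with $a\le k_0$. We take $\eta$ so small that $K_0,\dots,K_{k_0}$ and $T$ lie in $\Omega_\eta$.

\begin{lemma}\label{lem:generators}
Let $a>b$. Then $\tilde K_a$ meets $\tilde K_b+m$ only if $m=e_I$ for some $I$. In that case they meet transversally in one point, which lies in the flat parts and defines a generator $\theta_I\in CF^{|I|}(K_a,e_IK_b)$. Three translates of distinct levels have no common point. For all $\ell\in L$, the map $HF(K_a,\ell K_b)\to HW(K_a,\ell K_b)$ is an isomorphism.
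\end{lemma}
\begin{proof}
The two cubes overlap only if $m=e_I$, and then the coordinates $z$ are injective over their union. In these coordinates the two Lagrangians are graphs over $e^{\pi\ii s_a}\RR^N$ and $e^{\pi\ii s_b}\RR^N$, with Lipschitz constants $O(2^{-b}\epsilon_0)$. These subspaces make an angle of at least $2^{-b-1}\pi s_\infty$. For small $\epsilon_0$, the contraction principle gives exactly one intersection point, which is transverse, and none at infinity. The corresponding products of lines meet at distance $O(2^b)$ from the origin, so the point lies in the flat parts. Three tangents to a circle are never concurrent, so there are no triple points.

On the cover, degrees can be computed with the logarithmic volume form, one factor at a time. The point of $U_s\cap U_{s'}$ has degree $\lceil s'-s\rceil$ in $CF(U_s,U_{s'})$. So $\theta_I$ has degree $|I|$.

The same angle estimate shows that $\Theta_sK_a$ is disjoint from $\ell K_b$ at infinity for $0\le s\le1/4$. Now apply (A2), and then Lemma~\ref{lem:wrap} to $\Theta_{1/4}K_a$.
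\end{proof}

\subsection{Weights and the action of $S$}\label{sec:weights}
For tuples of translates of the $K_a$, we choose almost complex structures that are standard near $D$. This does not obstruct regularity, since the boundary of every polygon lies away from $D$. Let $n_j$ be the intersection number of a holomorphic polygon with $D_j$. Then $n_j\ge0$.

Suppose the polygon has inputs $\theta_{I_1},\dots,\theta_{I_d}$ and output $\theta_I$. Around its boundary $x_j$ winds $n_j$ times, so $\phi$ changes by $An$. Following the lifted boundary through the corners gives
\begin{equation}\label{eq:winding}
e_{I_1}+\dots+e_{I_d}=e_I+An .
\end{equation}
Count each polygon with the monomial $r^n=\prod r_j^{n_j}$. This defines a directed $R$-linear category $\cD$ with objects $\sigma K_a$, and by \eqref{eq:winding} it has weights in $\ZZ^N$. The category $\cD\otimes_R\KK$ is the full subcategory of $\cO$ on these objects.

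\begin{lemma}\label{lem:action}
For $a>b$ there are identifications $\cD(\sigma K_a,\sigma'K_b)=R\otimes\Lambda\otimes\cU(\sigma,\sigma')$ compatible with the action of $S$. The differential of $\cD$ is zero.
\end{lemma}
\begin{proof}
The orientation line of $\theta_I$ is the determinant line of a Cauchy--Riemann operator. Its boundary condition is a graded path between the two tangent spaces, with a Pin structure \cite[(11h)]{Se1}. We take the path that rotates each coordinate line at constant speed, and the Pin structure of the rotating frame. The operator is then the direct sum of $N$ one-dimensional operators. Their determinant lines are odd for $i\in I$ and even for $i\notin I$. Choosing generators $1$ and $\theta$ in dimension one therefore identifies the sum of the orientation lines with the graded tensor power $\langle1,\theta\rangle^{\otimes N}=\Lambda$.

The brane $\sigma K_a$ is the graded Lagrangian $K_a$ with its frame permuted by $\sigma$. An isomorphism of its Pin structure with that of $K_a$ is a lift of $\sigma$ to $\tilde S$. Changing the lift reverses the induced identification of orientation lines. This gives the factor $\cU(\sigma,\sigma')$. If the same lift is used at both ends, then $\sigma$ acts by permuting the summands of the operator. So it permutes the tensor factors with Koszul signs, which is the given action on $\Lambda$.

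The differential vanishes by Lemma~\ref{lem:arith}(1).
\end{proof}

\subsection{Strips and triangles that avoid $D$}
The line $U_s$ meets the circle $|z|=\rho$ in two points. We call them $p^-$, where $\phi=s+O(1/\rho)$, and $p^+$, where $\phi=s+1+O(1/\rho)$. So $K_a\cap T$ consists of points $p_I^a$, where $I$ is the set of factors equal to $p^+$. We grade $T$ in $Y$, relative to the logarithmic volume form, so that $p^a_I\in CF(K_a,T)$ has degree $|I|$.

We also count polygons whose last side lies on $T$. For these we use almost complex structures that are $G^{diag}_W$-equivariant, standard near $D$, and standard along the side on $T$. For strips and triangles with sides on $T$ and on translates of $K_0,\dots,K_{k_0}$, we take all almost complex structures close to the standard one.

\begin{lemma}\label{lem:flat}
Consider only levels at most $k_0$ and polygons with $n=0$.
\begin{enumerate}
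\item For three levels $a>b>e$, the composition is the graded tensor product of $N$ copies of a composition with $1\cdot1=\pm1$, $\ 1\cdot\theta=\pm\theta$, $\ \theta\cdot1=\pm\theta$ and $\theta\cdot\theta=0$.
\item Let $I_0=\{1,\dots,N\}$ and $I=I_0\setminus\{i\}$. There is exactly one strip with input $p_I^a$ and output $p^a_{I_0}$. The number of triangles with inputs $\theta_l$ and $p^a_I$ and output $p^{a+1}_{I_0}$ is one if $l=i$, and zero otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
First use the standard complex structure. A polygon with $n=0$ lies in $Y$ and lifts to the universal cover. The functions $M_i^{1/2}$ turn it into a holomorphic polygon in Euclidean $\CC^N$. Its boundary lies in $\Omega_\eta$, where these functions are the $z_i$. By Stokes' theorem its area is determined by its corners, and does not depend on $\epsilon_0$.

The Lagrangians have bounded geometry uniformly in $\epsilon_0$, and outside a fixed ball they are uniformly far apart. The monotonicity lemma therefore confines the polygon to a ball independent of $\epsilon_0$. For small $\epsilon_0$, its boundary lies in the flat parts.

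So our moduli spaces are products of one-dimensional ones, with boundary on the lines and the circle, lifted to the universal cover of $\CC^*$. Strips and triangles have no domain moduli, and in dimension one they are automatically regular \cite[(13a)]{Se1}. A rigid triangle is thus a product of immersed triangles with convex corners. A rigid strip is an immersed bigon in one factor and is constant in the others.

For (1), take the lines $U_{s_a}$, $U_{s_b+m}$ and $U_{s_e+m+m'}$ with $m,m'\in\{0,1\}$. In the plane they bound exactly one triangle. Its sides occur in counterclockwise order, as one sees for $m=m'=0$; the other three triangles have parallel sides and so are homothetic to this one. The triangle contains the origin exactly when $m=m'=1$. In the other three cases it lifts to the cover, and these cases give the three nonzero products. The linearized operators, the orientation operators and the frames all split into one-dimensional summands. Gluing of determinant lines commutes with direct sums up to Koszul signs, so the signs are those of the graded tensor product.

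For (2), the bigon from $p^-$ to $p^+$ is the segment of the disc $|z|\le\rho$ cut off by $U_{s_a}$ that does not contain the origin. The triangle with inputs $(1,p^+)$ and output $p^+$ is the thin sector between $U_{s_a}$ and $U_{s_{a+1}}$, from their crossing to the circle. The triangle with inputs $(\theta,p^-)$ and output $p^+$ is the thin sector between $U_{s_a+1}$ and $U_{s_{a+1}}$. Each is unique, since its boundary is determined by its corners. If $l\ne i$, the $l$-th factor would have inputs $(\theta,p^+)$ and index $-1$, so there is no triangle.

These moduli spaces are regular, and those of negative dimension are empty. By Gromov compactness and $n_j\ge0$, the counts are the same for nearby almost complex structures.
\end{proof}

\subsection{Polygons that cross $D$}
Fix $j$ and put $k=|v_j|$. Let $N_j$ be the number of rigid polygons with $n=e_j$, with sides on translates of $K_k,K_{k-1},\dots,K_0$, with $k$ inputs of degree one, and with output $1$.

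\begin{proposition}\label{prop:odd}
The number $N_j$ is odd.
\end{proposition}

The idea, as in \cite{CHL}, is that the Floer complex with $T$ should be a matrix factorization of the difference of two disc potentials. We need only a finite piece of this structure.

\begin{proof}
We work over $\mathbb F_2$, so no orientations are needed. For $0\le a\le k$, let $C_a=CF(K_a,T;\mathbb F_2)$. Since $T$ is invariant under $G_W^{diag}$, we identify this space with its translates. It lies in degrees $0,\dots,N$, and its top degree is spanned by $o_a=p^a_{I_0}$.

For $b\le a$, define $d_0^{ab},d_1^{ab}:C_b\to C_a$ by counting rigid polygons with sides on translates of $K_a,K_{a-1},\dots,K_b$ and on $T$. At each of the $a-b$ corners between consecutive levels we insert $\sum_i\theta_i$. For $d_0$ we require $n=0$, and for $d_1$ we require $n=e_j$. The logarithmic volume form has simple poles along $D$, so $d_0$ has degree $1$ and $d_1$ has degree $-1$.

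\emph{Step 1: areas.} Consider such a polygon with input $p_{I'}^b$ and output $p_I^a$. Let $m$ be the total weight of its other inputs, so that $|m|=a-b$. The total change of $\phi$ around the boundary is $An$. So its change along the side on $T$ is
\[
An-m+e_I-e_{I'}+(s_a-s_b)\one+O(1/\rho).
\]
On $T$ we have $\lambda=\rho^2\sum d\phi_i$. The other sides contribute $O(\rho)$ to $\int\lambda$, because $\lambda$ has a linear primitive on the flat parts. Since $|I|-|I'|=1-2|n|$, the area is
\[
\rho^2\bigl(|An|-(a-b)+1-2|n|+N(s_a-s_b)\bigr)+O(\rho),
\]
with an error term independent of $\epsilon_0$ and $\eta$. Recall that $N(s_a-s_b)<1/10$. For large $\rho$, positivity of area gives
\begin{equation}\label{eq:vanish}
d_0^{ab}=0\quad\text{for }a-b\ge2,\qquad\qquad d_1^{k0}=0 .
\end{equation}

\emph{Step 2: relations.} Suppose that $N_j$ is even. Consider the one-dimensional moduli spaces of the same kind with $b=0$ and $n=e_j$. They have three types of ends.

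First, the polygon may break into two polygons, each with a side on $T$.

Second, a polygon with no side on $T$ may split off. Its output has degree $2$ once we include the factor $r^n$. If it has $n=0$, then by \eqref{eq:low} it is a triangle, and such triangles cancel in pairs by Lemma~\ref{lem:flat}(1). If it has $n=e_j$, then it has $k$ inputs and output $1$, and the number of such ends is a multiple of $N_j$.

Third, a disc with boundary on $T$ may bubble off. Discs on a product torus are given by Blaschke products. So the bubble has $n=e_j$ and Maslov index $2$; such discs are regular, and there is exactly one through each point of $T$ \cite{CO}. As in \cite{Oh}, the dimension count allows this only when the remaining component is a constant strip, and then the contribution is the identity.

Altogether,
\[
\sum_{e=0}^a\bigl(d_0^{ae}d_1^{e0}+d_1^{ae}d_0^{e0}\bigr)=\begin{cases}\id&a=0,\\0&0<a\le k.\end{cases}
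\]

\emph{Step 3: the contradiction.} Apply these relations to $o_0$. We have $d_0^{e0}o_0=0$ for degree reasons. Let $g_e\in\mathbb F_2$ be the sum of the coefficients of the element $d_1^{e0}o_0$, which has degree $N-1$. By Lemma~\ref{lem:flat}(2) and \eqref{eq:vanish}, the relations become
\[
g_0=1,\qquad g_a+g_{a-1}=0\quad(0<a\le k).
\]
So $g_k=1$. But $g_k=0$ by \eqref{eq:vanish}.
\end{proof}

\subsection{The deformation defined by $K$}

\begin{proposition}\label{prop:A}
There is a deformation $\cA$ with all coefficients nonzero, and a cohomologically fully faithful functor $\cA\otimes_R\KK\to\cW$ sending $\sigma$ to $\sigma K$. The functor is $\KK$-linear, weight-preserving and $S$-equivariant.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:arith}(2), $HF^0(K_{a+1},K_a)$ is spanned by $1=\theta_\emptyset$. The continuation element of the isotopy $K(s)$ lies in this group and is invertible in $\cW$. By Lemmas~\ref{lem:generators} and~\ref{lem:action} the object $K_a$ is nonzero, so the continuation element is a nonzero multiple of $1$. Let $C$ consist of these elements and their $S$-translates.

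By Lemma~\ref{lem:generators}, composing a morphism between distinct levels with an element of $C$, on either side, is an isomorphism after base change to $\KK$. These maps are diagonal with constant entries, so they are already isomorphisms over $R$. Thus (A1) gives
\[
H\cD[C^{-1}](\sigma K_a,\sigma'K_b)=\cD(\sigma K_a,\sigma'K_b)\qquad(a>b).
\]
The morphism complexes of $\cD[C^{-1}]$ are bar complexes, hence semi-free over $R$, and they have free cohomology. So they are $R$-linearly homotopy equivalent to their cohomology. Consequently the functor $\cD[C^{-1}]\otimes_R\KK\to\cW$ is cohomologically fully faithful, again by Lemma~\ref{lem:generators}.

Let $\cA$ be a minimal model of the full subcategory of $\cD[C^{-1}]$ on the objects $\sigma K_0$. Since $S$ acts freely on objects, the contractions can be chosen equivariantly. We identify $\cA(\sigma,\sigma')$ with $\cD(\sigma K_1,\sigma'K_0)$ by composing with $1$. Composition in $\cA$ is then computed on the levels $2,1,0$. On these levels we can choose the one-dimensional generators so that
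\[
1_{10}1_{21}=1_{20},\qquad\theta_{10}1_{21}=\theta_{20}=1_{10}\theta_{21}.
\]
Lemmas~\ref{lem:action} and~\ref{lem:flat}(1) now show that $\cA$ is a deformation.

Every object of $\cD[C^{-1}]$ is isomorphic to one of level $0$, so there is a functor $\Phi:\cD\to\cD[C^{-1}]\to\cA$ that sends the generators $1$ between consecutive levels to identities. By Lemma~\ref{lem:flat}(1), on levels at most $k_0$ it sends each generator $\theta_I$ to $\pm\theta_I$. Adjust the signs of these generators so that $\Phi^1\theta_I=\theta_I$, and apply Lemma~\ref{lem:functor} to $K_k,\dots,K_0$ with $k=|v_j|$. It follows that $\kappa_j$ is a signed count of the $N_j$ polygons of Proposition~\ref{prop:odd}. So $\kappa_j$ is an odd integer.
\end{proof}

\section{Mirror Symmetry for Nonabelian Groups}\label{sec:main}

\begin{theorem}\label{thm:equivariant}
The categories $\cW$ and $\cB_\KK\otimes\cU$ are joined by a chain of Morita equivalences that are $\KK$-linear, weight-preserving and $S$-equivariant. Thus
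\[
\cF(W)\simeq\MF(W^T,\Gamma)\otimes\cU
\]
as categories with an action of $S\ltimes L$, where $\ell\in L$ acts on the right-hand side by the twist $(-\ell)$.
\end{theorem}
\begin{proof}
By Propositions~\ref{prop:rigid}, \ref{prop:B} and~\ref{prop:A}, the categories $\cA$ and $\cB\otimes\cU$ are equivariantly homotopy equivalent over $R$, and hence over $\KK$. It remains to prove that the objects $\ell K$ split-generate $\cF(W)$.

Let $\mathcal K\subseteq\cF(W)$ be the subcategory they split-generate. By (B1) it is equivalent to $\MF(W^T,\Gamma)$, so by (B2) it is generated by an exceptional collection. Morphism spaces in $\cF(W)$ are finite-dimensional by (A3), so $\mathcal K$ is admissible. Since $\mathbf j$ permutes the objects $\ell K$, Lemma~\ref{lem:serre} shows that the left and right orthogonals of $\mathcal K$ coincide. Hence
\[
\cF(W)=\mathcal K\oplus\mathcal K^\perp .
\]
Each thimble is exceptional, so it lies in one of the two summands. Two thimbles whose vanishing cycles have nonzero intersection number lie in the same summand. The intersection graph is connected, so all thimbles lie in one summand. They generate $\cF(W)$ and $\mathcal K\ne0$, so $\mathcal K^\perp=0$.
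\end{proof}

\begin{theorem}\label{thm:main}
Let $W$ be an invertible polynomial, let $S$ be a group of permutations preserving $W$, and let $P\le L$ be $S$-invariant. Then
\[
\cF(W,S\ltimes P)\simeq\MF^\alpha(W^T,S\ltimes P^\perp).
\]
In particular, for $G=S\ltimes H$ there is an equivalence of $\ZZ/2$-graded categories
\[
\cF(W,G)\simeq\MF^\alpha(W^T,G^\vee).
\]
\end{theorem}
\begin{proof}
Apply $\Perf((-)_P\rtimes S)$ to the chain in Theorem~\ref{thm:equivariant}, and use Lemma~\ref{lem:Bcross}. If $P$ is the preimage of $H$, then $P^\perp=H^T$. In this case $c\in P$, so all the equivalences are $\KK$-linear.
\end{proof}

\begin{remark}
An odd permutation changes the sign of $dx_1\wedge\dots\wedge dx_N$. Our gradings use the square of this form, so such a permutation preserves the grading of $K$ while reversing its orientation. This is why the theorem involves no parity shift. If $S$ consists of even permutations, as it does under PC, one may equally use oriented Lagrangians with spin structures.
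\end{remark}

\begin{remark}
If $\alpha=0$, then Theorem~\ref{thm:main} and \cite[\S2.5]{PV1} identify the Hochschild homology of $\cF(W,G)$, as a vector space, with the B-model state space of $(W^T,G^\vee)$ used in \cite{CJMPW}. Comparing it directly with the A-model state space would require an equivariant open-closed map, which we do not construct.
\end{remark}

\section{The Parity Condition}\label{sec:PC}

Call an orthogonal representation $V$ of a finite group $Q$ \emph{even} if $\dim V^{Q'}$ is even for every subgroup $Q'\le Q$. Since $\det g=(-1)^{\dim V-\dim V^g}$, an even representation takes values in $SO(V)$. It lifts to $\Spin^c(V)$ exactly when the class of its spin cover vanishes in $H^2(Q,\CC^*)$. The proof below uses the reduction to Roquette's list of groups, which is familiar from the study of units of Burnside rings; compare \cite{Bo}.

\begin{proposition}\label{prop:even}
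Every even representation lifts to $\Spin^c(V)$.
\end{proposition}
\begin{proof}
The obstruction is killed by $2$, so it is detected on a Sylow $2$-subgroup. We may therefore assume that $Q$ is a $2$-group and that $V\ne0$. We use induction, first on $|Q|$ and then on $\dim V$. Note that a direct sum of representations that lift also lifts.

Suppose an irreducible summand of $V$ has kernel $Q'\ne1$. Then $V^{Q'}$ is a nonzero even representation of $Q/Q'$, and its orthogonal complement is even and has smaller dimension than $V$. Both lift by induction. So we may assume that every irreducible summand is faithful. Then every central involution acts as $-1$, so there is at most one.

\emph{Case 1: $Q$ has a normal subgroup isomorphic to $(\ZZ/2)^2$.} This subgroup meets the centre but is not central. Write it as $\langle g_0,g\rangle$ with $g_0$ central, and let $Q_0$ be its centralizer, which has index $2$. Then $V=V^{g}\oplus V^{gg_0}$, and the elements outside $Q_0$ exchange the two summands. So $V$ is induced from the representation $V'=V^g$ of $Q_0$. This representation is even, because $(V')^{Q'}=V^{\langle g,Q'\rangle}$. By induction it lifts.

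The two copies of $\Spin^c(V')$ in $\Spin^c(V'\oplus V')$ commute. The exchange of the summands has determinant $1$, since $\dim V'$ is even. A lift of it to $\Spin$ conjugates one copy to the other, and after multiplication by a scalar it has square $1$. We obtain homomorphisms
\[
Q\longrightarrow Q_0\wr\ZZ/2\longrightarrow\Spin^c(V')\wr\ZZ/2\longrightarrow\Spin^c(V),
\]
whose composite is the required lift.

\emph{Case 2: there is no such subgroup.} Then $Q$ is cyclic, generalized quaternion, semidihedral or dihedral \cite[Theorem 5.4.10]{Go}. In the first three cases $H^2(Q,\CC^*)=0$.

In the dihedral case, $V$ is a sum of planes $V_m$ with $m$ odd, where $V_m$ is the restriction of the representation of $O_2$ of weight $m$. A reflection fixes a line in each plane, so the number of planes is even. It suffices to lift $V_m\oplus V_{m'}$ as a representation of $O_2$. The circle $SO_2$ lifts to $\Spin_4$ because $m+m'$ is even. A reflection acts with determinant $1$, and conjugation by a lift of it inverts the lifted circle. After multiplication by a scalar this lift has square $1$. This gives the lift of $O_2$.
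\end{proof}

\begin{theorem}\label{thm:PC}
If $S$ satisfies the Parity Condition, then $\alpha=0$. Hence
\[
\cF(W,S\ltimes P)\simeq\MF(W^T,S\ltimes P^\perp)\qquad\text{and}\qquad\cF(W,G)\simeq\MF(W^T,G^\vee)
\]
for every $S$-invariant $P\le L$ and every $G=S\ltimes H$.
\end{theorem}
\begin{proof}
The permutation representation $\RR^N$, with a trivial line added if $N$ is odd, is even. Its spin cover is $\tilde S$. Apply Proposition~\ref{prop:even} and Theorem~\ref{thm:main}.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The twist cannot be omitted}
Let $W=x_1^2+\dots+x_4^2$, let $S=\langle(12)(34),(13)(24)\rangle$, and let $P=0$. The category $\MF(W^T,\Gamma)$ is generated by the exceptional object $E$, which is $S$-equivariant. So $\MF(W^T,S\ltimes\Gamma)\simeq\Perf\CC[S]$, and its Grothendieck group has rank $4$.

The lifts of the two generators of $S$ anticommute, so the twisted group algebra of $S$ is the matrix algebra $M_2(\CC)$. Hence $\cF(W,S\ltimes0)\simeq\Perf\CC$, and its Grothendieck group has rank $1$. The untwisted statement is therefore false here, although $S$ consists of even permutations.

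\subsection{The Parity Condition is not necessary}
Let $W=x_1^5+\dots+x_5^5$ and $S=\langle(123),(12)(45)\rangle$. This group has two orbits on five variables, so PC fails. But $S\cong S_3$ has $H^2(S,\CC^*)=0$. So $\cF(W,G)\simeq\MF(W^T,G^\vee)$ for every $S$-invariant $H$.

\subsection{Groups of odd order}
If $|S|$ is odd, then $\alpha=0$. This covers the examples of \cite[\S7.2 and \S7.4]{CJMPW}, where the conditions of that paper fail. For instance, take $W=x_1^3+\dots+x_6^3$, let $H$ be generated by the exponential grading operator, and let $S=\langle(123),(456)\rangle$. The Diagonal Scaling Condition of \cite{CJMPW} fails for this pair, but $\cF(W,G)\simeq\MF(W^T,G^\vee)$ holds.

\end{document}
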